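\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathbf F}
\newcommand{\Un}{\mathbf 1}
\newcommand{\vfi}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title[Functions of positive type on algebraic groups]{Rigidity of functions of positive type on simple algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

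\begin{abstract}
Let $k$ be an infinite field and $G$ an isotropic quasi-simple algebraic $k$-group. Bekka described the functions of positive type on the discrete group $G(k)$ which are invariant under conjugation by $G(k)^+$. We remove the invariance assumption: every function of positive type on $G(k)$ is the sum of one which factors through $G(k)/G(k)^+$ and one which tends to zero in density along every non-central conjugacy class. It follows that every non-trivial unitary representation of $PG(k)^+$ weakly contains the regular representation, and that $PG(k)^+$ has no proper confined subgroup.

The proof rests on a mean ergodic theorem for commutators with the unipotent radical of a parabolic subgroup, valid for all reductive groups in all characteristics. This theorem also gives the structure of the functions of positive type which are invariant only under the unipotent radical of a minimal parabolic subgroup.
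\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga$ be a discrete group. The functions of positive type on $\Ga$ are the coefficients $\vfi_\xi=\langle\pi(\cdot)\xi,\xi\rangle$ of its unitary representations $(\pi,\HH)$. Those with $\vfi(e)=1$ form a convex set $\PP(\Ga)$, which is compact for pointwise convergence. For $h\in\Ga$ and a non-empty finite set $F\subset\Ga$, put
$$
\vfi^h(g)=\vfi(h^{-1}gh),\qquad \vfi^F=\frac1{|F|}\sum_{h\in F}\vfi^h .
$$

\begin{definition}
Let $V$ be a subgroup of $\Ga$. A function $\vfi$ on $\Ga$ is \textbf{$V$-invariant} if $\vfi^v=\vfi$ for all $v\in V$. The $\Ga$-invariant elements of $\PP(\Ga)$ are the \textbf{traces} of $\Ga$, and the extreme traces are its \textbf{characters}.
\end{definition}

The characters of groups of Lie type over infinite fields were determined by Kirillov \cite{Kir}, Ov\v{c}innikov \cite{Ovc} and Peterson--Thom \cite{PT} for split groups, and by Bekka \cite{Bek} for isotropic groups in general. Later results concern non-reductive groups over number fields \cite{BF} and lattices (see, for instance, \cite{DGGHL}).

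A trace is a fixed point for the action of $\Ga$ on $\PP(\Ga)$. To study arbitrary unitary representations, or actions without an invariant measure, one has to understand the other orbits as well. Boutonnet and Houdayer \cite{BH} initiated this study for lattices of higher rank. It led to the notion of \textbf{charmenability} \cite{BBHP,BBH}, whose first axiom asks that every non-empty compact convex invariant subset of $\PP(\Ga)$ contain a trace. Bader, Boutonnet, Houdayer and Peterson \cite[Theorem A]{BBHP} proved that quasi-simple groups over global fields are charmenable. Their method uses Poisson boundaries and lattices in locally compact groups, and such lattices are not available over a general field.

\medskip
Let $k$ be an infinite field and $G$ a connected semisimple $k$-group which is quasi-simple over $k$, that is, whose proper normal $k$-subgroups are finite. Groups of $k$-points always carry the discrete topology. We write $G(k)^+$ for the normal subgroup of $G(k)$ generated by the $k$-points of the unipotent radicals of the parabolic $k$-subgroups, and $PG(k)^+$ for $G(k)^+$ modulo its center. The latter group is simple when $G$ is $k$-isotropic \cite{Tits}. The main theorem of \cite{Bek} states that a $G(k)^+$-invariant function of positive type on $G(k)$ is the sum of one which is constant on $G(k)^+$ and one which is supported on the center $Z(G)(k)$. Our main result treats all functions of positive type.

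\begin{thmx}\label{ThmA}
Let $k$ be an infinite field and $G$ a quasi-simple $k$-group. There is a net $(F_i)$ of finite subsets of $G(k)^+$, which is a sequence if $k$ is countable, with the following properties.
\begin{itemize}
\item[(i)] Every $\vfi\in\PP(G(k))$ is a sum $\vfi_1+\vfi_2$ of functions of positive type such that $\vfi_1$ factors through $G(k)/G(k)^+$ and
$$
\lim_i\frac1{|F_i|}\sum_{h\in F_i}|\vfi_2(h^{-1}gh)|=0\qquad\text{for all } g\in G(k)\setminus Z(G)(k).
$$
\item[(ii)] If $g,g'$ are non-central and $gG(k)^+=g'G(k)^+$, then $\vfi^{F_i}(g)-\vfi^{F_i}(g')$ tends to $0$, uniformly in $\vfi\in\PP(G(k))$.
\end{itemize}
\end{thmx}

If $\vfi$ is $G(k)^+$-invariant, then so is $\vfi_2$, and (i) reduces to Bekka's theorem. One may view (i) as a substitute, for the discrete group $G(k)$, of the Howe--Moore theorem \cite{HM}.

We deduce Theorem~\ref{ThmA} from a mean ergodic theorem. Set $[g,v]=g^{-1}v^{-1}gv$, and let $[g,V]$ be the subgroup generated by the $[g,v]$ with $v\in V$. A \textbf{F{\o}lner net} in $V$ is a net of non-empty finite sets $D_i\subset V$ such that $|vD_i\triangle D_i|/|D_i|\to0$ for all $v\in V$. In a unitary representation on $\HH$, we denote by $E_A$ the orthogonal projection onto the space $\HH^A$ of vectors fixed by a subgroup $A$.

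\begin{thmx}\label{ThmB}
Let $G$ be a connected reductive group over an infinite field $k$, and let $V$ be the group of $k$-points of the unipotent radical of a parabolic $k$-subgroup. For every unitary representation $\pi$ of $G(k)$, every $g\in G(k)$ and every F{\o}lner net $(D_i)$ in $V$, we have
$$
\lim_i\frac1{|D_i|}\sum_{v\in D_i}\pi([g,v])=E_{[g,V]}
$$
in the strong operator topology.
\end{thmx}

Theorem~\ref{ThmB} also shows that invariance under a unipotent subgroup suffices for exact vanishing. Let $P$ be a minimal parabolic $k$-subgroup, $U$ the group of $k$-points of its unipotent radical, and $\Delta$ the set of simple $k$-roots. For $I\subset\Delta$, let $P_I\supset P$ be the standard parabolic subgroup of type $I$, and let $N_I$ be the normal subgroup of $P_I(k)$ generated by the root groups of the roots $\pm\alpha$, $\alpha\in I$. Thus $P_\Delta=G$ and $N_\Delta=G(k)^+$.

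\begin{thmx}\label{ThmC}
Let $k$ and $G$ be as in Theorem~\ref{ThmB}, and let $\vfi\in\PP(G(k))$ be $U$-invariant.
\begin{itemize}
\item[(i)] We have $\vfi=\sum_{I\subset\Delta}\vfi_I$, where $\vfi_I$ is a $U$-invariant function of positive type which is constant on $N_I$ and vanishes outside $P_I(k)$.
\item[(ii)] Suppose that $\vfi$ is extreme among the $U$-invariant elements of $\PP(G(k))$. Then, for every $g\in G(k)$, either $\vfi(g)=0$ or $\vfi=1$ on $[g,U]$.
\end{itemize}
\end{thmx}

For example, a function of positive type on $SL_n(k)$ which is invariant under the upper unitriangular matrices is constant on the set of matrices which are not block upper triangular.

Unlike the argument in \cite{Bek}, ours uses neither Tits' simplicity theorem nor the classification of the characters of $SL_2(k)$. Its starting point is that, in every unitary representation, the projections onto the fixed vectors of any two root groups commute. A tensor square argument (Proposition~\ref{PropErg}) then leads from fixed vectors to conjugation-invariant functions.

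In the following corollaries, $G$ is quasi-simple and isotropic over the infinite field $k$, and $\La=PG(k)^+$. We denote by $\la_\La$ the regular representation, by $\eps$ the trivial one, and by $\tau$ the canonical trace on the full group $C^*$-algebra $C^*(\La)$.

\begin{corx}\label{CorD}
\begin{itemize}
\item[(i)] Every unitary representation of $\La$ which is not a multiple of $\eps$ weakly contains $\la_\La$. Equivalently, every closed two-sided ideal of $C^*(\La)$ contains $\ker\eps$ or is contained in $\ker\la_\La$.
\item[(ii)] If $\pi$ does not weakly contain $\eps$, then $|F_i|^{-1}\sum_{h\in F_i}\pi(h^{-1}ah)$ converges in norm to $\tau(a)1$, for every $a\in C^*(\La)$.
\end{itemize}
\end{corx}

A subgroup is \textbf{confined} if there is a finite set of non-trivial elements which meets each of its conjugates.

\begin{corx}\label{CorE}
\begin{itemize}
\item[(i)] Every non-empty closed invariant subset of $\PP(\La)$, convex or not, contains a trace. In particular, $\La$ is charmenable.
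\item[(ii)] No proper subgroup of $\La$ is confined. Every minimal action of $\La$ on a compact Hausdorff space with more than one point is topologically free.
\end{itemize}
\end{corx}

Given a probability measure $\mu$ on $\La$, a function $\vfi\in\PP(\La)$ is \textbf{$\mu$-stationary} if it is equal to $\mu*\vfi:=\sum_h\mu(h)\vfi^h$.

\begin{corx}\label{CorF}
Assume that $k$ is countable. For a dense $G_\delta$ set of probability measures $\mu$ on $\La$, in the $\ell^1$-topology, every $\mu$-stationary $\vfi\in\PP(\La)$ is a convex combination of $\Un_\La$ and $\delta_e$. For these measures, almost every stabilizer of a $\mu$-stationary action on a standard probability space is $\{e\}$ or $\La$.
\end{corx}

\begin{remark}
(i) For global fields, \cite{BBHP} gives charmenability, and weak containment of the regular representation in the non-amenable representations. For algebraic extensions of finite fields, ideals and confined subgroups are treated in \cite{HZ}; see also \cite[Section 9.F]{BdH}. Corollary~\ref{CorF} is an analogue, for the full $C^*$-algebra, of results on the reduced $C^*$-algebra in \cite{HK,Alp}. Theorem~\ref{ThmC}(ii) has the same shape as the description of the characters of nilpotent groups in \cite{Howe,BF}.

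(ii) Convergence in density in Theorem~\ref{ThmA} cannot be replaced by vanishing at infinity, as $\vfi=\Un_U$ shows. The functions $\Un_{P_I(k)}$ show that all the summands in Theorem~\ref{ThmC}(i) are needed. Corollary~\ref{CorF} does not extend to all measures of full support (Proposition~\ref{PropCounter}).

(iii) As in \cite{Bek}, the results give no information when $G$ is anisotropic, since then $G(k)^+=\{e\}$.
\end{remark}

Section~\ref{S2} contains the Hilbert space arguments, and Section~\ref{S3} the facts we need about algebraic groups. The theorems are proved in Section~\ref{S4} and the corollaries in Section~\ref{S5}.

\section{Preliminary results on functions of positive type}\label{S2}

Let $(\pi,\HH)$ be a unitary representation of a group $\Ga$, let $A$ be a subgroup, and let $\vfi=\vfi_\xi$. Note that $\vfi^h=\vfi_{\pi(h)\xi}$. The vector $E_A\xi$ is the element of least norm in the closed convex hull of $\pi(A)\xi$. Hence
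\begin{equation}\label{EqMean}
m_A(\vfi):=\|E_A\xi\|^2=\inf_\nu\sum_{x,y\in A}\nu(x)\nu(y)\vfi(y^{-1}x),
\end{equation}
where $\nu$ runs over the finitely supported probability measures on $A$. We use the following standard facts.

\begin{itemize}
\item[(P1)] The number $m_A(\vfi)$ depends only on $\vfi|_A$ and decreases as $A$ grows. It is additive, positively homogeneous and upper semicontinuous in $\vfi$. If $A$ is normal and $\xi$ is cyclic, then $m_A(\vfi)=0$ if and only if $\HH^A=\{0\}$.

\item[(P2)] Since $|\vfi|^2$ is the coefficient of $\xi\otimes\bar\xi$, we have $m_A(|\vfi|^2)\ge m_A(\vfi)^2$. If $m_A(|\vfi|^2)>0$, then $\pi(A)$ commutes with a non-zero Hilbert--Schmidt operator, so $\pi|_A$ has a non-zero finite dimensional subrepresentation.

\item[(P3)] If $E_A$ and $E_B$ commute, then $E_AE_B=E_{\langle A,B\rangle}$. If $AB$ is a subgroup, for instance if $B$ normalizes $A$, then $E_AE_B=E_{AB}=E_BE_A$. Indeed, $\pi(A)\eta=\pi(AB)\eta$ for $\eta\in\HH^B$.

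\item[(P4)] Let $\mathcal C\subset\PP(\Ga)$ be compact and convex, and let $f$ be an upper semicontinuous affine function on $\mathcal C$. If $f\le m_A$ at the extreme points of $\mathcal C$, then $f\le m_A$ on $\mathcal C$. Indeed, by \eqref{EqMean}, $m_A$ is an infimum of continuous affine functions $\ell$, and each $f-\ell$ attains its maximum at an extreme point (Bauer's maximum principle).

\item[(P5)] Suppose that $\vfi\in\PP(\Ga)$ is $V$-invariant, with GNS triple $(\pi,\HH,\xi)$. Then $r(v)\pi(x)\xi=\pi(xv^{-1})\xi$ defines a unitary representation $r$ of $V$ commuting with $\pi(\Ga)$, and $\pi(v)r(v)\xi=\xi$. If $\vfi$ is extreme among the $V$-invariant elements of $\PP(\Ga)$, then $\pi(\Ga)\cup r(V)$ acts irreducibly. Indeed, a projection $z$ in the commutant gives a decomposition $\vfi=\vfi_{z\xi}+\vfi_{(1-z)\xi}$ into $V$-invariant functions. So $\vfi_{z\xi}$ is proportional to $\vfi$, and $z$ is scalar. (Compare \cite[Section 2]{BF}.)
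\end{itemize}

\begin{lemma}\label{LemNilComm}
Let $N$ be a nilpotent group generated by two subgroups $X$ and $Y$. Assume that every finite dimensional irreducible unitary representation of $N$ has dimension one. Then $E_YE_X=E_N$ in every unitary representation of $N$.
\end{lemma}

\begin{proof}
The assertion is equivalent to the inequality $m_Y(\vfi)\le m_N(\vfi)$ for all $\vfi\in\PP(N)$ with $\vfi=1$ on $X$. We argue by induction on the nilpotency class, the trivial group being obvious. These functions form a closed face of $\PP(N)$, so by (P4) we may assume that the GNS representation $\pi$ of $\vfi$ is irreducible. If $\pi$ has dimension one, then it is trivial on $X$ and the inequality is clear. Otherwise $\pi$ is infinite dimensional and $m_N(|\vfi|^2)=0$, by (P2). The center of $N$ acts by scalars, so $|\vfi|^2$ factors through $N/Z(N)$. By induction, $m_Y(\vfi)^2\le m_Y(|\vfi|^2)=0$.
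\end{proof}

For a subgroup $V$, let $C_V(\vfi)$ be the closed convex hull of $\{\vfi^v\mid v\in V\}$. Since $m_A$ is only semicontinuous, it may vanish on the conjugates of $\vfi$ without vanishing on $C_V(\vfi)$. This does not happen in nilpotent groups.

\begin{lemma}\label{LemNoJump}
Let $A$ be a normal subgroup of a nilpotent group $N$, and let $\vfi$ be a function of positive type on $N$ with $m_A(\vfi)=0$. Then $m_A$ vanishes on $C_N(\vfi)$.
\end{lemma}

\begin{proof}
Set $A_0=A$ and $A_{j+1}=[A_j,N]$, so that $A_j$ is trivial for large $j$. Write $\vfi=\vfi_\xi$. The vectors $\xi_j=(E_{A_{j+1}}-E_{A_j})\xi$ have sum $\xi$ and lie in mutually orthogonal $N$-invariant subspaces. Hence $\vfi=\sum_j\vfi_{\xi_j}$, and every $\psi\in C_N(\vfi)$ is a finite sum $\sum_j\psi_j$ with $\psi_j\in C_N(\vfi_{\xi_j})$. Since $\xi_j$ is fixed by $[A_j,N]$, all the conjugates of $\vfi_{\xi_j}$ agree on $A_j$. Therefore $m_A(\psi_j)\le m_{A_j}(\psi_j)=m_{A_j}(\vfi_{\xi_j})=0$.
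\end{proof}

Let now $V$ be a subgroup of $\Ga$ and $g\in\Ga$. Put
$$
V'=g^{-1}Vg,\qquad H=\langle V,V'\rangle,\qquad A=[g,V].
$$
The identity
\begin{equation}\label{EqCocycle}
[g,uv]=[g,v]\,v^{-1}[g,u]v
\end{equation}
shows that $V$ normalizes $A$. Hence $H=AV$ and $A$ is normal in $H$. The next proposition is our main tool.

\begin{proposition}\label{PropErg}
Assume that $V$ is nilpotent and that the following conditions hold.
\begin{itemize}
\item[(a)] $E_{V'}E_V=E_H$ in every unitary representation of $H$.
\item[(b)] Every finite dimensional irreducible unitary representation of $A$ whose equivalence class has a finite $H$-orbit is trivial on $[A,H]$.
\item[(c)] If $\vfi\in\PP(H)$ and $m_A(\vfi)=0$, then $m_A$ vanishes on $C_V(\vfi)$.
\end{itemize}
Then $|D_i|^{-1}\sum_{v\in D_i}\pi([g,v])$ converges strongly to $E_A$, for every unitary representation $\pi$ of $H$ and every F{\o}lner net $(D_i)$ in $V$.
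\end{proposition}

\begin{proof}
Let $\vfi\in\PP(H)$ be $V$-invariant, with GNS triple $(\pi,\HH,\xi)$, and let $r$ be as in (P5). Then $\rho(v)=\pi(g^{-1}vg)r(v)$ is a unitary representation of $V$, and $\rho(v^{-1})\xi=\pi([g,v])\xi$. So $\vfi_*(v)=\vfi([g,v^{-1}])$ is of positive type on $V$. Put
$$
\kappa(\vfi)=m_V(\vfi_*)=\inf_\nu\Big\|\sum_{v\in V}\nu(v)\pi([g,v])\xi\Big\|^2 .
$$
By (P1) and (P2), $\kappa$ is affine and upper semicontinuous, and $\kappa(|\vfi|^2)\ge\kappa(\vfi)^2$. We first show that
\begin{equation}\label{EqKey}
\kappa(\vfi)\le m_A(\vfi)\qquad\text{for every $V$-invariant }\vfi\in\PP(H).
\end{equation}

Let $V^{(1)}=V$ and $V^{(j+1)}=[V^{(j)},V]$. Let $\mathcal C_j$ be the set of $V$-invariant $\vfi\in\PP(H)$ which are equal to $1$ on $V^{(j)}$. This is a closed face of the set of all $V$-invariant elements of $\PP(H)$, and it is the whole set for large $j$. We prove \eqref{EqKey} on $\mathcal C_j$ by induction on $j$. For $\vfi\in\mathcal C_1$, the representation $r$ is trivial, and (a) gives
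$$
\kappa(\vfi)=\|E_{V'}\xi\|^2=\|E_H\xi\|^2\le m_A(\vfi).
$$

Assume \eqref{EqKey} on $\mathcal C_j$ and let $\vfi\in\mathcal C_{j+1}$. By (P4), we may assume that $\vfi$ is extreme. We may also assume that $\kappa(\vfi)>0$. As $r$ is trivial on $V^{(j+1)}$, the group $r(V^{(j)})$ commutes with $\pi(H)\cup r(V)$, and so consists of scalars by (P5). Thus $|\vfi|^2\in\mathcal C_j$, and
$$
m_A(|\vfi|^2)\ge\kappa(|\vfi|^2)\ge\kappa(\vfi)^2>0 .
$$
By (P2), the closed span of the finite dimensional subrepresentations of $\pi|_A$ is non-zero. It is invariant under $\pi(H)$ and $r(V)$, hence equal to $\HH$. So $\HH=\bigoplus_\sigma\HH_\sigma$, where the $\HH_\sigma$ are the isotypic components of the finite dimensional irreducible representations $\sigma$ of $A$.

The operators $\pi(v)r(v)$ fix $\xi$ and permute the $\HH_\sigma$ according to the action of $V$ on the classes $\sigma$. The norms of the components $\xi_\sigma$ of $\xi$ are therefore constant along the $V$-orbits, which are also the $H$-orbits. Hence $\xi_\sigma=0$ unless the orbit of $\sigma$ is finite. By (b), the normal subgroup $[A,H]$ fixes $\xi$, and so acts trivially on $\HH$. Now \eqref{EqCocycle} shows that $v\mapsto\pi([g,v])$ is a homomorphism from $V$ onto $\pi(A)$. Thus $\kappa(\vfi)=m_A(\vfi)$, and \eqref{EqKey} is proved.

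\smallskip
Let now $(\pi,\HH)$ be any unitary representation of $H$. The conclusion is obvious on $\HH^A$, so we may assume that $\HH^A=\{0\}$. Let $\xi$ be a unit vector, $\vfi=\vfi_\xi$, and
$$
\eta_i=\frac1{|D_i|}\sum_{v\in D_i}\pi([g,v])\xi .
$$
By compactness, it suffices to show that $\eta_i\to0$ along any subnet on which $\vfi^{D_i}$ has a limit $\psi$. Such a limit is $V$-invariant and lies in $C_V(\vfi)$. By (c) and \eqref{EqKey}, $\kappa(\psi)=0$. Given $\delta>0$, there is therefore a finitely supported probability measure $\nu$ on $V$ such that the element $a=\sum_u\nu(u)[g,u]$ of $\mathbf C[H]$ satisfies $\psi(a^*a)<\delta$. By the F{\o}lner property, the distance from $\eta_i$ to
$$
\frac1{|D_i|}\sum_{v\in D_i}\sum_u\nu(u)\pi([g,uv])\xi=\frac1{|D_i|}\sum_{v\in D_i}\pi([g,v]v^{-1})\pi(a)\pi(v)\xi
$$
tends to $0$. As in van der Corput's lemma, the Cauchy--Schwarz inequality gives
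$$
\limsup_i\|\eta_i\|^2\le\lim_i\frac1{|D_i|}\sum_{v\in D_i}\|\pi(a)\pi(v)\xi\|^2=\psi(a^*a)<\delta .
$$
This completes the proof.
\end{proof}

\section{Some facts about reductive groups}\label{S3}

Let $G$ be a connected reductive group over an infinite field $k$, let $S$ be a maximal $k$-split torus, and let $\Phi$ be the set of non-divisible $k$-roots. For a $k$-root $\alpha$, let $U_{(\alpha)}$ be the corresponding unipotent $k$-subgroup and $U_\alpha=U_{(\alpha)}(k)$. The group $U_{(2\alpha)}$ is trivial if $2\alpha$ is not a root. The groups $U_\alpha$ with $\alpha\in\Phi$ will be called the \textbf{root groups}, and we set $G_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$. We take the following facts from \cite[\S\S20--22]{Bor}, \cite[\S\S3--5]{BT65} and \cite[Chap.~IV, \S2]{Bou}.

\begin{itemize}
\item[(F1)] For $\alpha\in\Phi$, the group $U_{(2\alpha)}$ is central in $U_{(\alpha)}$. Both $U_{(2\alpha)}$ and $U_{(\alpha)}/U_{(2\alpha)}$ are vector groups over $k$, on which $S$ acts by the scalars $2\alpha$ and $\alpha$. The group of $k$-points of the quotient is $U_\alpha/U_{2\alpha}$.

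\item[(F2)] Let $\Psi$ be the intersection of $\Phi$ with a convex cone contained in an open half-space. The product map $\prod_{\alpha\in\Psi}U_{(\alpha)}\to G$, in any order, is a $k$-isomorphism of varieties onto a unipotent $k$-subgroup. We denote its group of $k$-points by $U_\Psi$. If $\alpha,\beta\in\Phi$ and $\beta\ne-\alpha$, then $[U_\alpha,U_\beta]$ lies in the group generated by the root groups $U_\gamma$ with $\gamma\in\mathbf R_{>0}\alpha+\mathbf R_{>0}\beta$.

\item[(F3)] Any two parabolic $k$-subgroups contain a common maximal $k$-split torus. The unipotent radical of a parabolic $k$-subgroup containing $S$ has $U_\Psi$ as its group of $k$-points, where $\Psi=\{\alpha\in\Phi\mid\langle\alpha,\la\rangle>0\}$ for some cocharacter $\la$ of $S$.

\item[(F4)] Let $P\supset S$ be a minimal parabolic $k$-subgroup, with $U$ and $P_I$ as in the introduction. Then $P(k)=Z_G(S)(k)U$ and $G(k)=U\,N_G(S)(k)\,U$. The subgroups of $G(k)$ containing $P(k)$ are the $P_I(k)$, and $n^{-1}P(k)n\subset P_I(k)$ implies $n\in P_I(k)$, for $n\in G(k)$. Every $u\in U_\alpha\setminus\{e\}$ lies in $U_{-\alpha}nU_{-\alpha}$ for some $n\in N_G(S)(k)$ representing the reflection in $\alpha$.
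\end{itemize}

Let $\alpha\in\Phi$. The image $\bar S$ of $S$ in the adjoint group is a split torus, and every basis of the root system is a basis of the character group of $\bar S$. Since $\alpha$ belongs to such a basis, there is a cocharacter $\omega$ of $\bar S$ with $\langle\alpha,\omega\rangle=1$. For $t\in k^*$, let $\theta_t$ be the $k$-automorphism of $G$ given by $\omega(t)$. It fixes $S$ pointwise and preserves the root groups.

A \textbf{curve} in a subgroup $L$ of $G(k)$ is a map $k\to L$ given by a $k$-morphism $\mathbf A^1\to G$.

\begin{lemma}\label{LemCurve}
\begin{itemize}
\item[(i)] Let $\alpha\in\Phi$ and $u\in U_\alpha$. Put $x(0)=e$ and $x(t)=\theta_t(u)$ for $t\ne0$. Then $x$ is a curve in $U_\alpha$, and there is $z$ in the vector space $U_{2\alpha}$ such that
$$
x(s+t)=x(s)\,x(t)\,(st\cdot z)\qquad\text{for all } s,t\in k .
$$
\item[(ii)] Let $L$ be a group generated by root groups, and $f$ a non-zero homomorphism from $L$ to an abelian group. There is a curve $x$ in $L$ such that $f\circ x$ is additive and non-zero.
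\end{itemize}
\end{lemma}

\begin{proof}
(i) Over an algebraic closure, $U_{(\alpha)}$ is a product of one-dimensional root subgroups, on each of which $\theta_t$ is multiplication by $t$ or $t^2$. So $x$ is a curve. By (F1), it is additive modulo $U_{(2\alpha)}$. Hence $(s,t)\mapsto x(t)^{-1}x(s)^{-1}x(s+t)$ is a polynomial map to the vector group $U_{(2\alpha)}$. Applying $\theta_c$, we see that it is homogeneous of degree $2$. It vanishes on both axes, and so has the form $st\cdot z$.

(ii) Choose $U_\alpha\subset L$ and $u\in U_\alpha$ with $f(u)\ne0$. If $f(z)\neq0$ for some $z\in U_{2\alpha}$, take $x(t)=t\cdot z$. Otherwise take the curve of (i).
\end{proof}

\begin{lemma}\label{LemMAP}
Let $\alpha\in\Phi$.
\begin{itemize}
\item[(i)] Let $n\in G_\alpha\cap N_G(S)(k)$ represent the reflection in $\alpha$. Then $h(t)=n^{-1}\theta_t(n)$ defines a homomorphism $h:k^*\to S(k)\cap G_\alpha$, and $\alpha(h(t))=t^{-2}$.
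\item[(ii)] Every finite dimensional unitary representation of $G_\alpha$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
(i) As $\theta_t$ preserves $G_\alpha$, we have $h(t)\in G_\alpha$. If $s\in S(\bar k)$ lifts $\omega(t)$, then $h(t)=(n^{-1}sn)s^{-1}$. So $h(t)\in S$ and $\alpha(h(t))=t^{-2}$. Since $\theta_t$ fixes $S$, we have $\theta_{tt'}(n)=\theta_t(nh(t'))=nh(t)h(t')$.

(ii) An element $n$ as in (i) exists by (F4). The group $k^*$ acts freely on the non-trivial unitary characters of any $k$-vector space. The characters of $U_{2\alpha}$ occurring in a finite dimensional unitary representation of $G_\alpha$ form a finite set. By (i), this set is stable under the infinite group of fourth powers in $k^*$. So $U_{2\alpha}$ acts trivially. The same argument, with squares, then applies to $U_\alpha/U_{2\alpha}$. Hence $U_\alpha$ and its conjugate $U_{-\alpha}$ act trivially.
\end{proof}

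Property (ii) passes to every group generated by conjugates of groups $G_\alpha$. In particular, such a group is perfect and has no proper subgroup of finite index. This applies to $G(k)^+$, which is generated by the $G_\alpha$ with $\alpha\in\Delta$ (see \cite[6.2]{BT73}).

The next lemma controls finite dimensional representations of groups of unipotent elements. It is easy in characteristic $0$. In positive characteristic these groups have many finite quotients, and we use a counting argument.

\begin{lemma}\label{LemConn}
Let $L$ and $N$ be groups generated by root groups, with $N$ contained in a unipotent $k$-subgroup of $G$. Let $K\subset A$ be normal subgroups of $N$. Assume that there is a map $\gamma:L\to A$ which sends curves to curves and induces a surjective homomorphism $L\to A/K[A,N]$.

Let $\sigma$ be a finite dimensional irreducible unitary representation of $A$ which is trivial on $K$ and whose class has a finite $N$-orbit. Then $\sigma$ is trivial on $[A,N]$.
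\end{lemma}

\begin{proof}
Suppose first that $k$ has characteristic $0$. Then $N$ is generated by divisible groups and has no proper subgroup of finite index. So the class of $\sigma$ is $N$-invariant. By Schur's lemma, the projectivization of $\sigma$ extends to a homomorphism $N\to PU(d)$, where $d=\dim\sigma$. The closure of its image is a connected compact nilpotent Lie group, hence a torus, and can be conjugated into the diagonal. Since $\sigma$ is irreducible, $d=1$. An $N$-invariant character of $A$ is trivial on $[A,N]$.

Suppose now that $k$ has characteristic $p>0$. Then $N$ has finite exponent, a power of $p$, and $\sigma(A)$ is finite by Burnside's theorem. Replacing $K$ by the intersection of the kernels of the conjugates of $\sigma$, we may assume that $A/K$ is finite. Put $B=[A,N]$ and assume, for a contradiction, that $B\not\subset K$.

The group $BK/K$ is a non-trivial finite normal $p$-subgroup of the nilpotent group $N/K$. So there is a non-zero homomorphism $\chi:B\to\FF_p$ vanishing on $[B,N]$ and on $B\cap K$. The pairing $(a,n)\mapsto\chi([a,n])$ on $A\times N$ is non-zero, is a homomorphism in each variable, and vanishes for $a\in KB$. Apply Lemma~\ref{LemCurve}(ii) to the homomorphism $l\mapsto\chi([\gamma(l),\cdot\,])$ on $L$, and let $x$ be the image under $\gamma$ of the resulting curve. Apply it again to the homomorphism $n\mapsto\chi([x(\cdot),n])$ on $N$, to get a curve $y$ in $N$. Setting $F(s,t)=[x(s),y(t)]$, we obtain a non-zero biadditive map
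$$
b=\chi\circ F:k\times k\to\FF_p .
$$
It has finite rank, because $A/K$ is finite. For $c\in k$ and an integer $q\ge1$, put
$$
F_{ij}(s,t)=F(c^is,c^jt),\qquad b_{ij}=\chi\circ F_{ij}\qquad(0\le i,j<q).
$$
We estimate the dimension of the $\FF_p$-span of the $b_{ij}$ in two ways.

\smallskip
\textit{The dimension is at most $Cq$, with $C$ independent of $c$ and $q$.} Embed $G$ in $GL_m$ over $k$ so that $N$ is upper unitriangular. Then $F=1+\sum_{d,d'}s^dt^{d'}M_{dd'}$ is a polynomial, with strictly upper triangular coefficients $M_{dd'}\in M_m(k)$. The non-unital $\FF_p$-subalgebra $\mathcal R$ of $M_m(k[s,t])$ generated by the $F_{ij}-1$ is spanned by products of fewer than $m$ generators. It is therefore contained in the $\FF_p$-span of the elements $c^l\Pi$, where $\Pi$ is a product of fewer than $m$ of the terms $s^dt^{d'}M_{dd'}$ and $0\le l\le mq\deg F$. So $\dim\mathcal R\le Cq$. The group generated by the $F_{ij}$ lies in the group $1+\mathcal R$, and has order at most $p^{Cq}$. Its elements map $k^2$ to $B$, and composition with $\chi$ is a homomorphism from this group onto the span of the $b_{ij}$. This gives the bound.

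\smallskip
\textit{For every $q$, the dimension is $q^2$ for some $c$.} The group $\widehat k=\mathrm{Hom}(k,\FF_p)$ is a $k$-vector space. So the space $\widehat k\otimes\widehat k$ of biadditive maps of finite rank is a free module over $k\otimes k$, tensor products being over $\FF_p$. In this module, $b_{ij}=(c^i\otimes c^j)b$. Let $w\in k\otimes k$ be a non-zero coordinate of $b$. It suffices to make the elements $(c^i\otimes c^j)w$ linearly independent over $\FF_p$. If $k$ contains a transcendental element $c$, they are independent, because $k\otimes k$ is free over the integral domain $\FF_p(c)\otimes\FF_p(c)$. Otherwise $w\in k_0\otimes k_0$ for a finite subfield $k_0$. As $k$ is infinite, we can choose $c$ of degree at least $q$ over $k_0$, and then the $c^i\otimes c^j$ are even independent over $k_0\otimes k_0$.

\smallskip
For $q>C$, the two estimates contradict each other.
\end{proof}

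We keep the notation of (F4). For $\alpha\in\Delta$, let $Q_\alpha=P_{\Delta\setminus\{\alpha\}}$. The group $N_I$ is generated by the $U$-conjugates of the $G_\alpha$ with $\alpha\in I$, and $P_I(k)=N_IP(k)$. Indeed, $P_I(k)$ is generated by these $G_\alpha$ together with $P(k)$, and $Z_G(S)(k)$ normalizes $U$ and each $G_\alpha$.

\begin{lemma}\label{LemGeneric}
If $\alpha\in\Delta$ and $g\in G(k)\setminus Q_\alpha(k)$, then $N_{\{\alpha\}}\subset[g,U]$. In particular, $[g,U]=G(k)^+$ for all $g$ in
$$
\Omega=G(k)\setminus\bigcup_{\alpha\in\Delta}Q_\alpha(k).
$$
\end{lemma}

\begin{proof}
Let $g\in UnU$ with $n\in N_G(S)(k)$. The group $H=\langle U,g^{-1}Ug\rangle=\langle U,n^{-1}Un\rangle$ is normalized by $Z_G(S)(k)$. So $HZ_G(S)(k)$ is a subgroup containing $P(k)$ and $n^{-1}P(k)n$. By (F4), it is some $P_I(k)$ and it contains $g$. Hence $\alpha\in I$. Being normal in $P_I(k)$ and containing $U_\alpha$, the group $H$ contains $G_\alpha$. Now $H/[g,U]$ is a quotient of the nilpotent group $U$, while $G_\alpha$ is perfect. So $[g,U]$ contains $G_\alpha$ and its $U$-conjugates. The last assertion follows, since $G(k)^+$ is normal and contains $U$.
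\end{proof}

\section{Proofs of Theorems~\ref{ThmA}, \ref{ThmB} and \ref{ThmC}}\label{S4}

\subsection{Proof of Theorem~\ref{ThmB}}
We will check the three conditions of Proposition~\ref{PropErg}. The affine group of $k$ is solvable, so there is a mean $\mm$ on $k$ which is invariant under translations and under multiplication by $k^*$. Since $k$ is infinite, $\mm(\{0\})=0$. Means of operators are taken in the weak sense. Recall that the average of a unitary representation over an invariant mean on the group is the projection onto the fixed vectors.

\medskip
$\bullet$ {\it First step.} Let $\alpha\in\Phi$ and $u\in U_\alpha$, and let $x$ and $z$ be as in Lemma~\ref{LemCurve}(i). We claim that, for every unitary representation $(\pi,\HH)$ of $U_\alpha$, the operator
$$
T_u=\int_k\pi(x(t))\,d\mm(t)
$$
is an orthogonal projection and that $T_u\ge E_{U_\alpha}$.

The line $kz$ is central in $U_\alpha$. On $\HH^{kz}$, the map $\pi\circ x$ is a representation of the additive group of $k$, and $T_u$ is the projection onto its fixed vectors. Let $\xi$ be orthogonal to $\HH^{kz}$, and let $s_1,\dots,s_q\in k$ be distinct. We have
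$$
x(t+s_l)^{-1}x(t+s_j)=x(s_l)^{-1}x(s_j)\,\big(t(s_j-s_l)\cdot z\big).
$$
For $j\ne l$, the mean over $t$ of $\langle\pi(x(t+s_j))\xi,\pi(x(t+s_l))\xi\rangle$ is therefore $\langle\pi(x(s_l)^{-1}x(s_j))E_{kz}\xi,\xi\rangle=0$. By translation invariance of $\mm$,
$$
\|T_u\xi\|^2\le\int_k\Big\|\frac1q\sum_{j=1}^q\pi(x(t+s_j))\xi\Big\|^2d\mm(t)=\frac{\|\xi\|^2}q .
$$
So $T_u\xi=0$, and the claim follows.

\medskip
$\bullet$ {\it Second step.} We claim that $E=E_{U_{-\alpha}}$ and $E'=E_{U_\alpha}$ commute in every unitary representation $\pi$ of $G_\alpha$.

For $u\in U_\alpha$, put $\Theta(u)=E\pi(u)E$. Fix $u\neq e$, and let $n\in G_\alpha$ be as in (F4), so that $u\in U_{-\alpha}nU_{-\alpha}$. Then $\Theta(u)=E\pi(n)E$. Since $\pi(n)^{-1}E\pi(n)=E'$, we get
\begin{equation}\label{EqModulus}
\Theta(u)^*\Theta(u)=EE'E .
\end{equation}
The point is to prove that $\Theta(u)$ is a positive operator. Let $h$ be as in Lemma~\ref{LemMAP}(i). For $t\ne0$, we have $x(t)=\theta_t(u)\in U_{-\alpha}nh(t)U_{-\alpha}$, and $h(t)$ normalizes $U_{-\alpha}$. So $\Theta(x(t))=\Theta(u)\pi(h(t))$. Taking the mean over $t$, and using now the invariance of $\mm$ under $k^*$, we obtain
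$$
ET_uE=\Theta(u)E_{h(k^*)} .
$$
If $E_{h(k^*)}\xi=0$, then \eqref{EqModulus} and the first step give
$$
\|\Theta(u)\xi\|^2=\langle EE'E\xi,\xi\rangle\le\langle ET_uE\xi,\xi\rangle=0 .
$$
Hence $\Theta(u)=\Theta(u)E_{h(k^*)}=ET_uE\ge0$.

By \eqref{EqModulus}, it follows that $\Theta(u)=(EE'E)^{1/2}$ for all $u\in U_\alpha\setminus\{e\}$. Averaging over an invariant mean on the infinite nilpotent group $U_\alpha$ gives $EE'E=(EE'E)^{1/2}$. So $EE'E$ is a projection. The operator $W=(1-E)E'E$ then satisfies $W^*W=EE'E-(EE'E)^2=0$. Thus $E'E=EE'E$ is self-adjoint, as claimed.

\medskip
$\bullet$ {\it Third step.} For all $\alpha,\beta\in\Phi$, the projections $E_{U_\alpha}$ and $E_{U_\beta}$ commute in every unitary representation of $\langle U_\alpha,U_\beta\rangle$.

By the second step, we may assume that $\beta\ne-\alpha$. By (F2), $N=\langle U_\alpha,U_\beta\rangle$ lies in a unipotent $k$-subgroup. Lemma~\ref{LemConn}, with $L=A=N$, $K=\{e\}$ and $\gamma=\mathrm{id}$, shows that the finite dimensional irreducible unitary representations of $N$ have dimension one. So Lemma~\ref{LemNilComm} applies.

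\medskip
Let now $V$ and $g$ be as in Theorem~\ref{ThmB}, and put $V'=g^{-1}Vg$, $H=\langle V,V'\rangle$ and $A=[g,V]$. By (F3), we can choose $S$ and cocharacters $\la,\la'$ of $S$ so that $V$ and $V'$ correspond to the sets of roots $\{\la>0\}$ and $\{\la'>0\}$. Here we regard cocharacters as linear functions of the roots. Set
\begin{align*}
V_0&=U_{\{\la>0,\ \la'\ge0\}}, & V_1&=U_{\{\la>0>\la'\}},\\
V_0'&=U_{\{\la'>0,\ \la\ge0\}}, & V_1'&=U_{\{\la'>0>\la\}}.
\end{align*}
By (F2), we have $V=V_1V_0$ and $V'=V_1'V_0'$, and the projections $\mathrm{pr}:V\to V_0$ and $\mathrm{pr}':V'\to V_0'$ are given by $k$-morphisms of varieties. Moreover, $V_0$ and $V_0'$ normalize each of $V,V',V_0,V_0'$. The group $V_0V'$ lies in a unipotent $k$-subgroup, since $\la+q\la'$ is positive on its roots for large $q$. So does its subgroup $N=V_0V_0'$.

Let $R$ be the normal subgroup of $H$ generated by $V_1$ and $V_1'$. Then $H=RN$, and $H/R$ is nilpotent. The roots of $V_1'$ are the opposites of those of $V_1$, so $R$ is generated by conjugates of groups $G_\alpha$. By Lemma~\ref{LemMAP}, $R$ is perfect and its finite dimensional unitary representations are trivial. As $H/A$ is nilpotent, we have $R\subset A$. Finally, put
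$$
X=R\cap V,\qquad Y=R\cap V' .
$$

\medskip
$\bullet$ {\it Fourth step.} We claim that $E_XE_Y=E_R$ and $E_VE_{V'}=E_H$ in every unitary representation of $H$. In particular, condition (a) holds.

Let $X_0=R\cap V_0$ and $Y_0=R\cap V_0'$, so that $X=V_1X_0$ and $Y=V_1'Y_0$. By (P3), $E_X=E_{X_0}E_{V_1}$ and $E_Y=E_{V_1'}E_{Y_0}$. As $Y_0$ normalizes $X$, the projection $E_{Y_0}$ commutes with $E_X$. Likewise, $E_{X_0}$ commutes with $E_Y$ and with $E_{Y_0}$. Therefore
$$
E_XE_Y=E_{Y_0}E_XE_YE_{X_0}=(E_{X_0}E_{Y_0})\,(E_{V_1}E_{V_1'})\,(E_{X_0}E_{Y_0}).
$$
By the third step, $E_{V_1}$ and $E_{V_1'}$ are products of mutually commuting projections $E_{U_\alpha}$. So the right-hand side is self-adjoint, and $E_XE_Y=E_{\langle X,Y\rangle}$. The subgroup $\langle X,Y\rangle$ of $R$ contains $V_1$ and $V_1'$, and is normalized by $V_0$ and $V_0'$. It is thus normal in $H$, and equal to $R$.

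Since $VR=V_0R$ and $V'R=V_0'R$, it follows that
$$
E_VE_{V'}=E_VE_XE_YE_{V'}=E_VE_RE_{V'}=E_{V_0}E_RE_{V_0'} .
$$
The last three projections commute, and their product is $E_H$.

\medskip
$\bullet$ {\it Fifth step.} Condition (b) holds.

Let $\sigma$ be a finite dimensional irreducible unitary representation of $A$ whose class has a finite $H$-orbit. It is trivial on $R$. Since $A=R(A\cap N)$, its restriction to $A\cap N$ is irreducible. For $v\in V$, put
$$
\gamma(v)=\mathrm{pr}'(g^{-1}v^{-1}g)\,\mathrm{pr}(v)\in N .
$$
This map sends curves to curves. We have $\gamma(v)\equiv[g,v]$ modulo $R$, so $\gamma(v)\in A\cap N$. Let $K=R\cap N$. The isomorphism $N/K\cong H/R$ identifies $(A\cap N)/K[A\cap N,N]$ with $A/R[A,H]$. By \eqref{EqCocycle}, $\gamma$ induces a surjective homomorphism from $V$ to this group. Lemma~\ref{LemConn}, with $L=V$, shows that $\sigma$ is trivial on $[A\cap N,N]$. It is therefore trivial on $[A,H]\subset R\,[A\cap N,N]$.

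\medskip
$\bullet$ {\it Sixth step.} Condition (c) holds.

Let $\vfi\in\PP(H)$ with $m_A(\vfi)=0$, and let $(\pi,\HH,\xi)$ be its GNS triple. Then $\HH^A=\{0\}$. Write $\xi=\xi_1+\xi_2+\xi_3$, where
$$
\xi_1=E_R\xi,\qquad\xi_2=(E_X-E_R)\xi,\qquad\xi_3=(1-E_X)\xi .
$$
The function $3\sum_j\vfi_{\xi_j}-\vfi=\sum_{j<l}\vfi_{\xi_j-\xi_l}$ is of positive type. By compactness, for every $\psi\in C_V(\vfi)$ there are $\psi_j\in C_V(\vfi_{\xi_j})$ such that $3\sum_j\psi_j-\psi$ is of positive type. So it suffices to show that $m_A(\psi_j)=0$ for $j=1,2,3$. We apply Lemma~\ref{LemNoJump} in three different nilpotent groups.

The function $\vfi_{\xi_1}$ factors through $H/R$. The lemma, for the normal subgroup $A/R$ of $H/R$, gives $m_A(\psi_1)=0$.

The vector $\xi_2$ is fixed by $X$, and $V=V_0X$. So $C_V(\vfi_{\xi_2})=C_{V_0}(\vfi_{\xi_2})$. By the fourth step, $E_Y\xi_2=0$. The lemma, for the normal subgroup $Y$ of $V_0Y\subset V_0V'$, gives $m_A(\psi_2)\le m_Y(\psi_2)=0$.

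Finally, $E_X\xi_3=0$. The lemma, for the normal subgroup $X$ of $V$, gives $m_A(\psi_3)\le m_X(\psi_3)=0$.

\medskip
Theorem~\ref{ThmB} now follows from Proposition~\ref{PropErg}. \qed

\subsection{Proof of Theorem~\ref{ThmA}}
If $G$ is anisotropic, take $F_i=\{e\}$ and $\vfi_1=\vfi$. We assume that $G$ is isotropic. Then $G(k)^+$ is Zariski dense in $G$ \cite[3.2]{Tits}. So every coset $gG(k)^+$ meets the set $\Omega$ of Lemma~\ref{LemGeneric}. We choose a point $\bar g\in\Omega\cap gG(k)^+$, depending only on the coset.

\medskip
$\bullet$ {\it First step.} Let $g\in\Omega$ and let $(D_j)$ be a F{\o}lner net in $U$. We claim that $\vfi^{D_j}(g)-\vfi^{D_j}(\bar g)\to0$, uniformly in $\vfi\in\PP(G(k))$.

Otherwise, a subnet of functions $\vfi_j^{D_j}$ converges to some $\psi\in\PP(G(k))$ with $\psi(g)\ne\psi(\bar g)$. The function $\psi$ is $U$-invariant. Let $(\pi,\HH,\xi)$ be its GNS triple. Then $\psi(g)=\langle\pi(g)\pi([g,u])\xi,\xi\rangle$ for all $u\in U$. By Theorem~\ref{ThmB} and Lemma~\ref{LemGeneric}, $\psi(g)=\langle\pi(g)E_{G(k)^+}\xi,\xi\rangle$. The same formula holds for $\bar g$ and gives the same value, a contradiction.

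\medskip
$\bullet$ {\it Second step.} For every finite set of non-central elements of $G(k)$, some $h\in G(k)^+$ conjugates all of them into $\Omega$.

Let $g$ be non-central and $\alpha\in\Delta$. The set $\{h\in G\mid h^{-1}gh\in Q_\alpha\}$ is Zariski closed. If it were all of $G$, the Zariski closure of the normal subgroup of $G(k)$ generated by $g$ would be a normal $k$-subgroup of $G$ contained in $Q_\alpha$. It would then be finite, hence central, which is false. As $G$ is irreducible and $G(k)^+$ is dense, finitely many such sets cannot cover $G(k)^+$.

\medskip
$\bullet$ {\it Third step.} We construct the sets $F_i$.

The indices are the pairs $i=(\Sigma,n)$, with $\Sigma\subset G(k)$ finite and $n\ge1$, ordered in the obvious way. If $k$ is countable, we keep only an increasing cofinal sequence of them. By the second step, choose $h_i\in G(k)^+$ with $h_i^{-1}gh_i\in\Omega$ for all non-central $g\in\Sigma$. Note that $h_i^{-1}gh_i\in gG(k)^+$. By the first step, there is a non-empty finite set $D_i\subset U$ such that $|uD_i\triangle D_i|\le|D_i|/n$ for $u\in\Sigma\cap U$, and
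$$
|\vfi^{D_i}(h_i^{-1}gh_i)-\vfi^{D_i}(\bar g)|\le1/n
$$
for all non-central $g\in\Sigma$ and all $\vfi\in\PP(G(k))$. Put $F_i=h_iD_i$. Then $(D_i)$ is a F{\o}lner net in $U$, and for every non-central $g$,
\begin{equation}\label{EqUniform}
\vfi^{F_i}(g)-\vfi^{D_i}(\bar g)\to0\quad\text{uniformly in }\vfi\in\PP(G(k)).
\end{equation}
This proves (ii).

To prove (i), let $(\pi,\HH,\xi)$ be the GNS triple of $\vfi$, and let $\vfi_1$ and $\vfi_2$ be the coefficients of $E_{G(k)^+}\xi$ and $(1-E_{G(k)^+})\xi$. Since $G(k)^+$ is normal, $\vfi=\vfi_1+\vfi_2$ and $\vfi_1$ factors through $G(k)/G(k)^+$. By Lemma~\ref{LemMAP} and (P2), the function $\psi=|\vfi_2|^2$ satisfies $m_{G(k)^+}(\psi)=0$. Theorem~\ref{ThmB} and Lemma~\ref{LemGeneric} give $\psi^{D_i}(\bar g)\to0$. By \eqref{EqUniform}, $\psi^{F_i}(g)\to0$ for every non-central $g$, and we conclude by the Cauchy--Schwarz inequality. \qed

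\subsection{Proof of Theorem~\ref{ThmC}}
Let $(\pi,\HH,\xi)$ be the GNS triple of $\vfi$, and let $r$ be the representation of $U$ from (P5). Let $\KK$ be the space of vectors fixed by all $\pi(u)r(u)$, $u\in U$; it contains $\xi$. For $\eta,\zeta\in\KK$, the function $\langle\pi(\cdot)\eta,\zeta\rangle$ is $U$-invariant. So Theorem~\ref{ThmB} gives
\begin{equation}\label{EqCoeff}
\langle\pi(g)\eta,\zeta\rangle=\langle\pi(g)E_{[g,U]}\eta,\zeta\rangle\qquad\text{for all } g\in G(k).
\end{equation}

(i) For $\alpha\in\Delta$, the projection $q_\alpha=E_{N_{\{\alpha\}}}$ commutes with $\pi(U)$ and $r(U)$, and so preserves $\KK$. Let $\eta,\zeta\in\KK$ with $q_\alpha\eta=0$. By \eqref{EqCoeff} and Lemma~\ref{LemGeneric}, the function $\langle\pi(\cdot)\eta,\zeta\rangle$ vanishes outside $Q_\alpha(k)$. If moreover $q_\alpha\zeta=\zeta$, this function is invariant under left translation by $N_{\{\alpha\}}$. As $N_{\{\alpha\}}\not\subset Q_\alpha(k)$, it then vanishes identically.

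Let $z_\alpha$ be the projection onto the closed span of $\pi(G(k))q_\alpha\KK$. We have just shown that $z_\alpha=q_\alpha$ on $\KK$. Now $z_\alpha$ commutes with $\pi(G(k))$, hence with every $q_\beta$. So the restrictions of the $q_\alpha$ to $\KK$ commute with each other. Put
$$
\xi_I=\prod_{\alpha\in I}q_\alpha\prod_{\alpha\notin I}(1-q_\alpha)\,\xi\in\KK,\qquad\vfi_I=\vfi_{\xi_I}.
$$
Then $\xi=\sum_I\xi_I$, and $\langle\pi(\cdot)\xi_I,\xi_J\rangle=0$ for $I\ne J$. So $\vfi=\sum_I\vfi_I$. The vector $\xi_I$ is fixed by $N_I$, and $\vfi_I$ vanishes outside $\bigcap_{\alpha\notin I}Q_\alpha(k)=P_I(k)$.

(ii) By extremality, $\vfi$ is proportional to some $\vfi_I$. Let $\vfi(g)\ne0$. Then $g\in N_Ig'$ for some $g'\in P(k)$, and $\vfi(g')=\vfi(g)$. The group $A=[g',U]$ is a normal subgroup of $U$, and $m_A(\vfi)>0$ by \eqref{EqCoeff}. Since $\langle r(a)\xi,\xi\rangle=\overline{\vfi(a)}$ for $a\in A$, the space of $r(A)$-fixed vectors is non-zero. It is invariant under $\pi(G(k))$ and $r(U)$, and so equals $\HH$ by (P5). Hence $\vfi=1$ on $A$, and therefore on $[g,U]\subset N_IA$. \qed

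\section{Proofs of the corollaries and a counterexample}\label{S5}

By Zariski density, the center of $G(k)^+$ is $Z(G)(k)\cap G(k)^+$. Given $\vfi\in\PP(\La)$, lift it to $G(k)^+$, extend it by zero to $G(k)$, and apply Theorem~\ref{ThmA}. The function $\vfi_1$ constructed in the proof is equal to $m_\La(\vfi)$ on $G(k)^+$. Thus
\begin{equation}\label{EqLambda}
\frac1{|F_i|}\sum_{h\in F_i}|\vfi^h(g)-m_\La(\vfi)|\to0\qquad\text{for all } g\in\La\setminus\{e\}.
\end{equation}
Moreover, for $g,g'\in\La\setminus\{e\}$,
\begin{equation}\label{EqLambdaU}
\vfi^{F_i}(g)-\vfi^{F_i}(g')\to0\qquad\text{uniformly in }\vfi\in\PP(\La).
\end{equation}
In particular, the traces of $\La$ are the convex combinations of $\Un_\La$ and $\delta_e$. Every proper subgroup $L$ of $\La$ has infinite index, by Lemma~\ref{LemMAP}, so that $m_\La(\Un_L)=0$.

\subsection{Proof of Corollary~\ref{CorD}}
(i) Choose a unit vector $\xi$ orthogonal to the invariant vectors of the given representation $\pi$. By \eqref{EqLambda}, $\delta_e$ is the pointwise limit of the functions $\vfi_\xi^{F_i}$, which are convex combinations of coefficients of $\pi$. So $\la_\La$ is weakly contained in $\pi$. The statement on ideals follows, since every closed two-sided ideal is the kernel of a representation.

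(ii) For $a\in C^*(\La)$, put $M_i(a)=|F_i|^{-1}\sum_{h\in F_i}h^{-1}ah$. The norm of an element is at most twice the supremum of the moduli of its values on states. So \eqref{EqLambdaU} gives $\|M_i(g-g')\|\to0$ for $g,g'\ne e$. These differences and the unit span a dense subspace of $\ker(\eps-\tau)$. Hence $M_i(a)\to\tau(a)1$ in norm whenever $\eps(a)=\tau(a)$. If $\pi\neq0$ does not weakly contain $\eps$, there is $b\in\ker\pi$ with $\eps(b)=1$. By (i), $\tau(b)=0$. For an arbitrary $a$, apply the previous convergence to $a+(\tau(a)-\eps(a))b$. \qed

\subsection{Proof of Corollary~\ref{CorE}}
Summing \eqref{EqLambda} over a finite subset of $\La\setminus\{e\}$, we see that the trace $m_\La(\vfi)\Un_\La+(1-m_\La(\vfi))\delta_e$ lies in the closure of the orbit of $\vfi$. This proves the first assertion of (i). The second axiom of charmenability asks that every character be supported on the amenable radical or generate an amenable von Neumann algebra. It is satisfied by $\delta_e$ and by $\Un_\La$.

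For a proper subgroup $L$, the function $\delta_e$ is thus a limit of conjugates of $\Un_L$. So $L$ is not confined. Consider a minimal action on a compact space, and suppose that some $g\ne e$ fixes pointwise a non-empty open set $O$. Finitely many translates $h_jO$ cover the space, so every stabilizer contains one of the elements $h_jgh_j^{-1}$. The stabilizers are therefore confined, hence equal to $\La$, and the space is a point. \qed

\subsection{Proof of Corollary~\ref{CorF}}
Fix $g,g'\in\La\setminus\{e\}$ and $n\ge1$. Let $\mathcal M$ be the set of probability measures $\mu$ admitting a $\mu$-stationary $\vfi\in\PP(\La)$ with $|\vfi(g)-\vfi(g')|\ge1/n$. It is closed, since $\PP(\La)$ is compact and $(\mu,\vfi)\mapsto\mu*\vfi$ is continuous. By Baire's theorem, it suffices to show that $\mathcal M$ has empty interior.

Suppose that $\nu$ is an interior point, and let $\nu_i$ be the image in $\La$ of the uniform measure on $F_i$. For some $\delta\in(0,1)$, all the measures $(1-\delta)\nu+\delta\nu_i$ lie in $\mathcal M$. So there are $\vfi_i\in\PP(\La)$ with
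$$
\vfi_i=(1-\delta)\,\nu*\vfi_i+\delta\,\vfi_i^{F_i},\qquad|\vfi_i(g)-\vfi_i(g')|\ge1/n .
$$
Along a subsequence, $\vfi_i\to\vfi$ and $\vfi_i^{F_i}\to\psi$. By \eqref{EqLambdaU}, $\psi$ is constant on $\La\setminus\{e\}$, so $\nu*\psi=\psi$. Thus $\vfi-\psi=(1-\delta)\,\nu*(\vfi-\psi)$. Taking supremum norms gives $\vfi=\psi$, which contradicts $\vfi(g)\neq\vfi(g')$.

Let $\mu$ belong to the resulting dense $G_\delta$ set, and consider a $\mu$-stationary action on $(X,m)$. The function $\vfi=\int_X\Un_{\La_x}\,dm(x)$ is $\mu$-stationary, hence a trace. For $g\ne e$, \eqref{EqLambda} and dominated convergence give
$$
m\{x\mid gx=x\}=\lim_i\vfi^{F_i}(g)=m\{x\mid\La_x=\La\}.
$$
As $\La$ is countable, almost every stabilizer is $\{e\}$ or $\La$. \qed

\subsection{Corollary~\ref{CorF} does not hold for all measures}
The following construction uses the records of a heavy-tailed random walk, a technique from \cite{FHTV}. See \cite{CGS} for related constructions of stationary random subgroups.

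\begin{proposition}\label{PropCounter}
On $\La=PSL_2(\mathbf Q)$, there are a probability measure $\mu$ of full support and a $\mu$-stationary $\psi\in\PP(\La)$ which is not a trace.
\end{proposition}

\begin{proof}
Call a subgroup $L$ of $\La$ \textit{small} if it is torsion-free and some non-empty open interval $J_0\subset\mathbf P^1(\mathbf R)$ satisfies $lJ_0\cap J_0=\emptyset$ for all $l\in L\setminus\{e\}$. Such a group is a Fuchsian group of the second kind. It acts freely and properly discontinuously on a dense open subset $O$ of $\mathbf P^1(\mathbf R)$.

We claim that, for $L$ small and $\Sigma\subset\La$ finite, there is $b\in\La$ such that $L$ and the groups $(ba)^{-1}L(ba)$, $a\in\Sigma$, generate a small group. We may assume that the cosets $aL$, $a\in\Sigma$, are distinct. Choose $a_0$ in a further coset, and put $\Sigma'=\Sigma\cup\{a_0\}$. Choose a transcendental real number $x$ with $a^{-1}x\in O$ for all $a\in\Sigma'$. As $x$ has trivial stabilizer in $\La$, these points lie in distinct $L$-orbits. So there is an open interval $J\ni x$ such that the intervals $la^{-1}J$, for $(l,a)\in L\times\Sigma'$, are pairwise disjoint. Choose $b\in\La$ mapping the complement of $J$ into $J_0$. For $t\in L\Sigma^{-1}$, every non-trivial element of $K_t=tb^{-1}Lbt^{-1}$ maps the complement of $tJ$ into $tJ$. By ping-pong, the group $K$ generated by the $K_t$ is their free product, and its non-trivial elements map $La_0^{-1}J$ into $\bigcup_t tJ$. As $L$ normalizes $K$, the group in the claim is $K\rtimes L$. It is torsion-free, and the interval $a_0^{-1}J$ shows that it is small.

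Let $(a_j)_{j\ge1}$ enumerate $\La$. Put $r_j=10/(j+9)$ and $\delta_j=1/(j+10)$, and choose $n_j$ with $(1-r_j)^{n_j}\le\delta_j$. Let $g$ be the translation $x\mapsto x+1$ and $L_0=\langle g\rangle$. Inductively, let $\Sigma_j$ be the set of products of at most $n_j$ elements of $\{a_i,b_i\mid i<j\}$, including $e$. By the claim, choose $b_j$ and a small group $L_j\supset L_{j-1}$ containing $(b_ja)^{-1}L_{j-1}(b_ja)$ for all $a\in\Sigma_j$. The group $L=\bigcup_jL_j$ is torsion-free.

Draw a \textit{level} $\ell\geq1$ with $\mathbf P(\ell\ge j)=r_j$, so that $\mathbf P(\ell=j\mid\ell\ge j)=\delta_j$. Then take $a_\ell$ with probability $\delta_\ell$ and $b_\ell$ otherwise. The law $\mu$ of this element has full support. Let $w_n=x_1\cdots x_n$ be a product of independent such steps. Let $B_j$ be the event that the first step of level $\ge j$ has level exactly $j$, and that one of the following occurs: the choice $a_j$ is made at this step; the next step of level $\ge j$ has level $j$; more than $n_j$ steps lie between these two. Then $\mathbf P(B_j)\le3\delta_j^2$, and $\sum_j3\delta_j^2\le3/10$. Outside $\bigcup_jB_j$, every $w_n$ has the form $b_{j_1}s_1\cdots b_{j_q}s_q$ with $j_1<\dots<j_q$ and $s_l\in\Sigma_{j_l}$. Then $w_n^{-1}gw_n\in L$.

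Hence $(\mu^{*n}*\Un_L)(g)\ge7/10$ for all $n$, while $\mu^{*n}*\Un_L$ vanishes on the elements of order $2$. Any limit point $\psi$ of the Ces\`aro means of this sequence is $\mu$-stationary and is not constant on $\La\setminus\{e\}$. So it is not a trace.
\end{proof}

\end{document}
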